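# Localization and Poisson statistics for the white-noise Schrödinger operator in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the low-energy spectrum of the renormalized operator $-\Delta+\xi$, where $\xi$ is white noise on $\mathbb R^2$ or $\mathbb R^3$. Below a fixed energy we prove Anderson localization, smoothness and positivity of the density of states, and Poisson eigenvalue statistics at every energy. At the bottom of the spectrum in a large box we obtain Gumbel fluctuations and the eigenfunction shape conjectured by Hsu and Labbé. We also extend to these dimensions the Poisson limit theorem of Dumaz and Labbé for the stochastic Airy operator at high temperature.

## 1. Introduction

Dumaz and Labbé [DL1] showed that, as $\beta\to0$, the lowest eigenvalues of $-\partial_x^2+\frac\beta4x+\xi$ form a Poisson process and the eigenfunctions are localized with shape $1/\cosh$. Following McKean [McK], they had proved the same for $-\partial_x^2+\xi$ on a long interval [DL2]. They later proved Poisson statistics at higher energies [DL3]. These proofs use ordinary differential equations and do not extend to higher dimensions. We treat $d\in\{2,3\}$, the other dimensions in which white noise is subcritical.

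Let $\xi_\varepsilon$ be the convolution of $\xi$ with an even, compactly supported mollifier at scale $\varepsilon$. For suitable constants $c_\varepsilon\to\infty$, the operators $-\Delta+\xi_\varepsilon+c_\varepsilon$ converge in probability.

- On a *box* $U$ (a bounded open axis-parallel rectangle) with Dirichlet conditions, they converge in norm resolvent sense to an operator $H_U$ [La, MZ], following [AC].
- On $\mathbb R^d$ they converge in strong resolvent sense to an operator $H$ with spectrum $\mathbb R$ [HL2].

The $c_\varepsilon$ are determined up to a finite additive constant, which we fix arbitrarily.

Let $\lambda_1(U)\le\lambda_2(U)\le\cdots$ be the eigenvalues of $H_U$, and let $\varphi_k$ be real orthonormal eigenfunctions. Let $N_U(I)$ count the eigenvalues in $I$, and put $N_U(E)=N_U((-\infty,E])$. With $D_L=(-L/2,L/2)^d$, the integrated density of states is
$$N(E)=\lim_{L\to\infty}L^{-d}\,\mathbb E N_{D_L}(E).$$
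Let $Q\in H^1(\mathbb R^d)$ be the positive radial solution of $-\Delta Q+Q=Q^3$, and set
$$\alpha=2-\tfrac d2,\qquad \rho=\tfrac12\int Q^4,\qquad \psi_*=Q/\|Q\|_{L^2}.$$

### Previous results

The first-order asymptotics $\lambda_k(D_L)\sim-(d\log L/\rho)^{1/\alpha}$ are due to Chouk and van Zuijlen [CZ] for $d=2$ and to Hsu and Labbé [HL1] for $d=3$. The Lifshitz tail $\log N(-t)\sim-\rho t^\alpha$ is proved in [Ma, MZ]. For $d=2$, Ueki [Ue] proved pure point spectrum with exponentially decaying eigenfunctions at low energy.

To my knowledge, localization was open for $d=3$, and the limiting eigenvalue statistics and eigenfunction shapes were open in both dimensions. At the bottom of the spectrum these are Conjectures 1.1 and 1.2 of [HL1]. For a different multidimensional continuum model, with bounded alloy-type potentials, Dietlein and Elgart [DE] proved Poisson statistics at almost every sufficiently low energy.

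### New results

For $z\in\mathbb Z^d$, let $1_z$ be the indicator of the *cell* $z+[-\frac12,\frac12)^d$, and put $\|u\|_z=\|1_zu\|_{L^2}$. Lattice distances are in the sup norm. There is a deterministic $E_0<0$ for which Theorems 1–3 hold.

**Theorem 1 (localization).** Almost surely, $H$ has pure point spectrum in $(-\infty,E_0]$, and $\|\varphi\|_z$ decays exponentially in $|z|$ for each corresponding eigenfunction $\varphi$. Moreover,
$$\mathbb E\sup_{t\in\mathbb R}\big\|1_y\,e^{-itH}1_{(-\infty,E_0]}(H)\,1_z\big\|\le Ce^{-c|y-z|^{1/10}}.$$

**Theorem 2 (density of states).** On $(-\infty,E_0]$, $N$ is $C^\infty$ and $n=N'$ is strictly positive. As $t\to\infty$,
$$n(-t)\sim\alpha\rho\,t^{\alpha-1}N(-t).$$

In the next two theorems, $(\lambda_k,\varphi_k)$ are the eigenpairs of $H_{D_L}$, and $m_k(dx)=L^d\varphi_k(Lx)^2dx$.

**Theorem 3 (Poisson statistics at all low energies).** Let $E_L\in[-\infty,E_0]$ satisfy $L^dN(E_L)\to T\in[0,\infty]$. Then
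$$\Xi_L=\sum_k\delta_{L^d(N(\lambda_k)-N(E_L))}\otimes m_k$$
converges in law, in the vague topology, to the Poisson process on $(-T,\infty)\times\overline{D_1}$ with Lebesgue intensity. In particular, for **every** $E\le E_0$, the points $L^d(\lambda_k-E)$ converge to a Poisson process of intensity $n(E)>0$.

Define $a_L$ and $b_L$ by
$$L^dN(-a_L)=1,\qquad b_L=\frac{a_L^{1-\alpha}}{\alpha\rho}.$$
Then $\rho a_L^\alpha\sim d\log L$.

**Theorem 4 (bottom of the spectrum).** Let $x_k$ maximize $|\varphi_k|$, and take $\varphi_k(x_k)>0$.

(a) Let $(s_k,X_k)$, with $s_1<s_2<\cdots$, be the points of a Poisson process on $\mathbb R\times D_1$ with intensity $e^s\,ds\,dx$. Then
$$\Big(\frac{\lambda_k+a_L}{b_L},\frac{x_k}L,m_k\Big)_{k\ge1}\Longrightarrow(s_k,X_k,\delta_{X_k})_{k\ge1}.$$

(b) For each $k$, in probability,
$$a_L^{-d/4}\varphi_k\big(x_k+\cdot/\sqrt{a_L}\big)\to\psi_*\ \text{ in }L^2\cap L^\infty,\qquad a_L^{-1}\xi\big(x_k+\cdot/\sqrt{a_L}\big)\to-Q^2\ \text{ as distributions}.$$

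**Theorem 5 (stochastic Airy operator on $\mathbb R^d$).** Let $(\lambda_k,\varphi_k)$ be the eigenpairs of $-\Delta+\frac\beta4|x|_2+\xi$, where $\beta/4=b_L/L$ and $|x|_2$ is the Euclidean norm. There are random centres $x_k$ such that, as $L\to\infty$, the sequence $((\lambda_k+a_L)/b_L,\,x_k/L)_k$ converges in law to the ordered points of a Poisson process with intensity $e^{s-|x|_2}ds\,dx$. For suitable signs, $\pm a_L^{-d/4}\varphi_k(x_k+\cdot/\sqrt{a_L})\to\psi_*$ in $L^2$, in probability.

Theorem 4(b) proves Conjecture 1.2 of [HL1]. Theorem 4(a) proves Conjecture 1.1 with the conjectured scale and limit, but with the centering defined through $N$, as in dimension one. The closed-form centering proposed in [HL1] is asymptotically equivalent to $a_L$. It can replace $a_L$ in (a) if and only if $N(-t)\sim t^{d/2}e^{-\rho t^\alpha}$. I do not determine the prefactor of $N$. That relation is already off by a factor $\pi$ for $d=1$, and for $d=2$ its validity depends on the additive constant in $c_\varepsilon$.

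### Method

Three arguments replace the one-dimensional tools.

1. Gaussian isoperimetry writes the noise locally as a tame realization plus an $L^2$ function. This controls the shape and multiplicity of deep wells (§3).
2. Concavity of $\lambda_1+\dots+\lambda_k$ gives a level-spacing bound that is nearly linear in the spacing and holds at all energies (§4).
3. Ehrhard's inequality allows us to differentiate the known logarithmic tail asymptotics (§6).

Below, $\|\cdot\|$ is the $L^2$ norm and $\Lambda_r(z)=z+(-r,r)^d$. The positive constants $C,c$ may change from line to line.

## 2. The quadratic form

The construction of the operator enters through the following statement. It is the "construction assumption" [MZ, Assumption 3.2(I)], verified for white noise in [MZ, §3.2]. We state it locally and with our sign convention.

> There are $\delta\in(0,1)$ and smooth random functions $W_\varepsilon$ such that, in probability, $W_\varepsilon$ converges in $C^\delta_{\rm loc}$ and $Y_\varepsilon=e^{2W_\varepsilon}(\xi_\varepsilon+c_\varepsilon-|\nabla W_\varepsilon|^2-\Delta W_\varepsilon)$ converges in $C^{\delta-1}_{\rm loc}$.

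By Schauder estimates we can write $Y_\varepsilon=-\operatorname{div}F_\varepsilon$, with $F_\varepsilon$ converging locally uniformly. Fix a sequence $\varepsilon\to0$ and a $\mathbb Z^d$-invariant set $\Omega_0$ of full measure on which $(W_\varepsilon,F_\varepsilon)\to(W,F)$.

Substitute $u=e^{W_\varepsilon}v$ in the form of the mollified operator and integrate by parts. The resulting forms converge in norm on $H^1_0(U)$. Hence $H_U$ has form domain $\mathcal D(U)=e^WH_0^1(U)$ and form
$$q(e^Wv,e^Wv')=\int e^{2W}\nabla\bar v\cdot\nabla v'+F\cdot\nabla(\bar vv').\tag{2.1}$$
We write $q(u)=q(u,u)$ and use three properties.

**(F1)** The family $(H_U)$ is stationary, and $H_U$ is determined by the noise in any neighbourhood of $\overline U$. Both facts are inherited from the mollified operators.

**(F2)** If $h\in L^2$ and both $\xi$ and $\xi+h$ lie in $\Omega_0$, then $H_U(\xi+h)=H_U(\xi)+h$ as forms. Indeed, both sides are the limit of $-\Delta+\xi_\varepsilon+h_\varepsilon+c_\varepsilon$, because $h_\varepsilon\to h$ in $L^2$ and $H^1\subset L^4$.

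**(F3)** For real Lipschitz $\chi$, formula (2.1) gives the IMS identity
$$q(\chi u)=\operatorname{Re}q(\chi^2u,u)+\|u\nabla\chi\|^2.\tag{2.2}$$
Suppose $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le\eta$ on $U$, with $\chi_i$ vanishing outside a box $\hat U_i$. Let $U_i\subset U$ be disjoint boxes. Then min–max gives
$$\sum_iN_{U_i}(E)\le N_U(E)\le\sum_iN_{\hat U_i}(E+\eta).\tag{2.3}$$
In particular, $N(E)=\sup_LL^{-d}\mathbb EN_{D_L}(E)$.

Put $\kappa_U=1+\max(0,-\lambda_1(U))$. On $\mathcal D(U)$ let $q^+(u)=q(u)+\kappa_U\|u\|^2$, so that $q^+(u)\ge\|u\|^2$.

**Lemma 2.1.** For real $u,v\in\mathcal D(U)$ and smooth real $\chi$, the quantity $J_\chi(u,v)=q(\chi u,v)-q(u,\chi v)$ depends only on $u,v$ near $\operatorname{supp}\nabla\chi$, and
$$|J_\chi(u,v)|\le2\|\nabla\chi\|_\infty\sqrt{q^+(u)q^+(v)}.$$

*Proof.* If $u=e^Wu'$ and $v=e^Wv'$, then $J_\chi=\int e^{2W}\nabla\chi\cdot(u'\nabla v'-v'\nabla u')$. For $w=u+iv$ and all real $s$,
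$$0\le q^+(e^{is\chi}w)=q^+(w)+2sJ_\chi(u,v)+s^2\|w\nabla\chi\|^2.$$
Thus $|J_\chi|\le\|\nabla\chi\|_\infty(q^+(u)+q^+(v))$. Replace $(u,v)$ by $(su,v/s)$ and optimize in $s$. ∎

Let $D$ be a box or $\mathbb R^d$, and let $\Lambda$ be a cube. Call a real $u\in L^2(\Lambda)$ an *$E$-solution in $\Lambda$*, relative to $D$, if for every $\theta\in C_c^\infty(\Lambda)$:

- $\theta u\in\mathcal D(\Lambda\cap D)$;
- $q(u,\theta v)=E\langle u,\theta v\rangle$ for all $v\in\mathcal D(\Lambda\cap D)$.

Eigenfunctions of $H_U$ with $\Lambda\cap D\subset U\subset D$ are examples.

**Lemma 2.2.** Let $E\le0$ and $r\ge4$, and let $u$ be an $E$-solution in $\Lambda=\Lambda_r(z)$. Let $\chi\in C_c^\infty(\Lambda_{r-1}(z))$ equal $1$ on $\Lambda_{r-2}(z)$, with $|\nabla\chi|\le C$. Put $S=\Lambda\setminus\Lambda_{r-3}(z)$. For every box $U$ with $\Lambda\cap D\subset U\subset D$,
$$\big\|\min(1,|H_U-E|)\,\chi u\big\|\le C\kappa_U\|u\|_{L^2(S)}.$$

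*Proof.* Take a cutoff $\theta$ supported in $S$ and equal to $1$ near $\operatorname{supp}\nabla\chi$. By (2.2), $q^+(\theta u)\le C\kappa_U\|u\|_{L^2(S)}^2$. For real $v\in\mathcal D(U)$,
$$q(\chi u,v)-E\langle\chi u,v\rangle=J_\chi(\theta u,v).$$
Expand $\chi u=\sum c_j\varphi_j$ in the eigenbasis of $H_U$. Lemma 2.1 and duality give
$$\sum_jc_j^2\frac{(\lambda_j-E)^2}{\lambda_j+\kappa_U}\le C\kappa_U\|u\|_{L^2(S)}^2.$$
Since $\lambda_j\le|\lambda_j-E|$, the fraction is at least $\min(1,|\lambda_j-E|)^2/(2\kappa_U)$. ∎

## 3. The local structure of the noise

Let $B=\Lambda_3(0)$. Choose a compact set $A\subset\Omega_0$ of distributions, with $\mathbb P(A)\ge\frac12$, on which the norms $\|W\|_{C^\delta}$, $\|F\|_\infty$ and $\|\xi\|_{C^{-7/4}}$ over $\Lambda_4(0)$ are bounded. For $z\in\mathbb Z^d$ put
$$R_z=\min\{\|h\|:\ (\xi-h)(z+\cdot)\in A\}.$$
The Gaussian isoperimetric inequality [Bo] gives
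$$\mathbb P(R_z>r)\le e^{-r^2/2}.\tag{3.1}$$

Fix $z$, a minimizer $h$, and $\eta\in(0,\frac1{10}]$. Let $W$ now denote the function associated with $\xi-h$. Mollify it, at a scale depending only on $\eta$, to obtain $\tilde W$ such that $g=e^{W-\tilde W}$ satisfies $|g-1|\le\eta$ on $B+z$. By (F2) and (2.1), $\mathcal D(U)=gH_0^1(U)$ for boxes $U\subset B+z$, and for real $w$
$$q(gw)=\int g^2|\nabla w|^2+2w\,\mathbf f\cdot\nabla w+(f_0+g^2h)w^2,\qquad|\mathbf f|,|f_0|\le C_\eta.\tag{3.2}$$
The constant $C_\eta$ is deterministic. Enlarging it, we get
$$q(gw)\ge(1-3\eta)\|\nabla w\|^2-C_\eta\|w\|^2+\int g^2hw^2.\tag{3.3}$$

Fix translates $\chi_z\in C_c^\infty(\Lambda_1(z))$ of one function, with $\sum_z\chi_z^2=1$. Put $C_0=\sup\sum_z|\nabla\chi_z|^2$.

**Lemma 3.1.** For a cube $\Lambda$ of side $\ell\ge1$ there is a random $K_\Lambda\ge\kappa_\Lambda$ with the following properties.

(i) $\mathbb P(K_\Lambda>t)\le C\ell^de^{-ct^\alpha}$.

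(ii) Given $K\ge1$ and $E\ge0$, there is a deterministic partition of $\Lambda$ into $M\le C\ell^d(K+E)^{d/2}$ equal cubes of side at most $1$, with averaging projection $\Pi$, such that on $\{K_\Lambda\le K\}$
$$\|u-\Pi u\|\le\tfrac12\|u\|\quad\text{for all }u\in\operatorname{Ran}1_{(-\infty,E]}(H_\Lambda).$$
In particular, $N_\Lambda(E)\le M$ on this event.

*Proof.* Take $\eta=\frac1{10}$, and let $g_z$ be the function $g$ at $z$. For $u\in\mathcal D(\Lambda)$ put $w_z=\chi_zu/g_z$. We have $\|w\|_{L^4}^2\le C\|\nabla w\|^{d/2}\|w\|^\alpha$, so (3.3) and Young's inequality give
$$q(\chi_zu)\ge\tfrac12\|\nabla w_z\|^2-C(1+R_z)^{2/\alpha}\|w_z\|^2.$$
Let $K_\Lambda=C\max(1+R_z)^{2/\alpha}$, over those $z$ for which $\Lambda_1(z)$ meets $\Lambda$. Then (i) follows from (3.1).

The function $w=\sum\chi_zw_z$ satisfies $|u-w|\le|u|/9$. Summing the last display and using (2.2),
$$c\|\nabla w\|^2+\|u\|^2\le q(u)+K_\Lambda\|u\|^2.$$
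For cubes of side $r$ and $u$ as in (ii), Poincaré's inequality now gives $\|u-\Pi u\|\le(\frac19+Cr\sqrt{K+E})\|u\|$. Choose $r$ to be a small multiple of $(K+E)^{-1/2}$. ∎

Apply this to the cubes $\Lambda_1(z)$ and use (2.3). For every box $U$ in a cube of side $\ell\ge1$ and every $p<\infty$, we obtain
$$\|N_U(E)\|_{L^p(\mathbb P)}\le C_{p,E}\,\ell^d,\qquad\|\kappa_U\|_{L^p(\mathbb P)}\le C_p\,\ell.\tag{3.4}$$
In the same way, $N$ is finite and $N(-\infty)=0$.

We next use the sharp Sobolev inequality and its compactness property [We, Kw, Li]:
$$\|\nabla w\|^2+\|w\|^2\ge\sqrt{2\rho}\,\|w\|_{L^4}^2.\tag{3.5}$$
Every real, $L^4$-normalized sequence that asymptotically attains equality converges in $H^1$, after translations and sign changes, to $Q/\|Q\|_{L^4}$.

**Lemma 3.2.** Consider a sequence of numbers $t\to\infty$, of realizations in $\Omega_0$, and of real functions $u\in\mathcal D(B)$, such that
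$$\|u\|\to1,\qquad q(u)\le-(1-o(1))t,\qquad R_0^2\le(2\rho+o(1))t^\alpha.$$
Then, for suitable points $y$ and signs,
$$\pm t^{-d/4}u(y+\cdot/\sqrt t)\to\psi_*,\qquad t^{-1}h(y+\cdot/\sqrt t)\to-Q^2\qquad\text{in }L^2(\mathbb R^d).$$

*Proof.* Let $\eta\to0$ so slowly that $C_\eta=o(t)$, and write $u=gw$. Put $\tilde w=t^{-d/4}w(\cdot/\sqrt t)$, $\tilde h=t^{-1}h(\cdot/\sqrt t)$ and $\tilde g=g(\cdot/\sqrt t)$. Then $\|\tilde w\|\to1$ and $\|\tilde h\|^2\le2\rho+o(1)$. By (3.3),
$$(1-o(1))\big(\|\nabla\tilde w\|^2+\|\tilde w\|^2\big)\le-\int\tilde g^2\tilde h\tilde w^2\le(\sqrt{2\rho}+o(1))\|\tilde w\|_{L^4}^2.$$
So $\tilde w$ asymptotically attains equality in (3.5). After translation, $\pm\tilde w\to\psi_*$ in $H^1$.

Since $\|\nabla Q\|^2+\|Q\|^2=2\rho$, the first inequality then gives $\liminf\langle-\tilde h,Q^2\rangle\ge2\rho=\|Q^2\|^2$. Together with the bound on $\|\tilde h\|$, this yields $\|\tilde h+Q^2\|\to0$. ∎

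By [HL1, Theorem 2], as $t\to\infty$ and uniformly in $\ell\ge1$,
$$e^{-(\rho+o(1))t^\alpha}\le\mathbb P(\lambda_1(D_\ell)\le-t)\le\ell^de^{-(\rho-o(1))t^\alpha}.\tag{3.6}$$
A second low eigenvalue has a strictly larger cost.

**Proposition 3.3.** There is $\rho'>\rho$ such that, for all $\ell\ge1$ and $t\ge0$,
$$\mathbb P(\lambda_2(D_\ell)\le-t)\le C\ell^{2d}e^{-\rho't^\alpha}.$$

*Proof.* We claim that, for some $c>0$ and all large $t$, the event $\lambda_2(B)\le-t$ forces $R_0^2>2(\rho+c)t^\alpha$. Otherwise Lemma 3.2 applies, along a sequence, to two orthonormal eigenfunctions with the same $h$. Their centres satisfy $\sqrt t\,|y-y'|\to0$, since the rescaled $h$ converges to $-Q^2$ around both. Their inner product then tends to $1$ in absolute value, a contradiction. By (3.1), $\mathbb P(\lambda_2(B)\le-t)\le e^{-(\rho+c)t^\alpha}$ for large $t$.

Now suppose $\lambda_2(D_\ell)\le-t$. Let $Z$ be the set of $z$ such that $\Lambda_1(z)$ meets $D_\ell$ and $\lambda_1(\Lambda_1(z))\le-t+C_0$. By (2.3), $Z$ contains a point $z_0$. By independence and (3.6), the probability that $Z$ has two points at distance at least $3$ is at most $C\ell^{2d}e^{-(2\rho-o(1))t^\alpha}$.

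If there are no such points, replace the functions $\chi_z$ with $|z-z_0|\le2$ by the square root of the sum of their squares. This does not increase $\sum|\nabla\chi_z|^2$, and (2.3) gives $\lambda_2(B+z_0)\le-t+C_0$. A union bound over $z_0$ finishes the proof. ∎

## 4. Wegner, level-spacing and Minami estimates

Averaging over one Gaussian mode is the usual route to a Wegner estimate for Gaussian potentials; see [FLM].

**Lemma 4.1.** Let $U$ be a box in a cube $\Lambda$ of side $\ell\ge1$. Let $\nu=\sum_kw_k\delta_{\lambda_k(U)}$, where the weights $w_k\in[0,1]$ are functions of $H_U$ that do not change when a constant is added to $H_U$. Then $\mathbb E\nu$ has a smooth density $p$, and
$$|p^{(j)}(E)|\le C_j\,\ell^{(j+1)d/2}\,\mathbb E\nu((-\infty,E+1]).$$

*Proof.* Write $\xi=\xi^\perp+X1_\Lambda$, where $X$ is centred Gaussian with variance $\ell^{-d}$ and independent of $\xi^\perp$. By (F2), $H_U-X$ is independent of $X$. So $\mathbb E\nu$ is the convolution of a measure with the law of $X$. The standard Gaussian density satisfies $|\phi^{(j)}(x)|\le C_j\int_{x-1}^{x+1}\phi$. Rescale this inequality and integrate it against that measure. ∎

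With (3.4), this gives
$$\mathbb EN_U(I)\le C\ell^{2d}|I|\qquad\text{for intervals }I\subset(-\infty,0].\tag{4.1}$$

The next lemma is deterministic. It handles eigenvalue clusters of any size and perturbations of any rank.

**Lemma 4.2.** Let $H'$ be self-adjoint and bounded below with compact resolvent, and let $0\le V\le1$. Let $\lambda_j(s)$ be the ordered eigenvalues of $H'+sV$, and put $G=\lambda_{k+1}-\lambda_k$. Write $V_{ij}=\langle\varphi_i,V\varphi_j\rangle$, and let $\sigma_k(s)^2$ be the maximum, over orthonormal eigenbases, of
$$(V_{k+1,k+1}-V_{kk})^2+4|V_{k,k+1}|^2.$$
Then
$$\int_{\{s:\,G(s)\le\delta\}}\sigma_k(s)^2\,ds\le8k\delta.$$

*Proof.* The sum $S_j=\lambda_1+\dots+\lambda_j$ is an infimum of affine functions of $s$ with slopes in $[0,j]$. So $S_j$ is concave, and $S_j'$ has total variation at most $j$. Since $G=S_{k+1}-2S_k+S_{k-1}$, the derivative $G'$ has total variation at most $4k$. Also $|G'|\le1$. Integration by parts gives
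$$\int_{\{G\le\delta\}}(G')^2=\int G'\,(G\wedge\delta)'\le(4k+2)\delta.$$

The eigenvalues can be arranged in analytic branches [Ka, Ch. VII]. Outside a discrete set of $s$, any two branches that meet at $\lambda_k(s)$ or $\lambda_{k+1}(s)$ coincide identically. At such $s$, the compression of $V$ to either eigenspace is the scalar given by the derivative of that eigenvalue.

If $G(s)=0$, it follows that $\sigma_k(s)=0$. If $G(s)>0$, then $G'=V_{k+1,k+1}-V_{kk}$, and second-order perturbation theory gives
$$-S_k''=2\sum_{i\le k<j}\frac{|V_{ij}|^2}{\lambda_j-\lambda_i}\ge\frac{2|V_{k,k+1}|^2}G.$$
Hence $\sigma_k^2\le(G')^2+2G|S_k''|$ almost everywhere. Since $\int|S_k''|\le k$, the integral is at most $(6k+2)\delta$. ∎

**Proposition 4.3 (level spacing).** For every $E\ge0$, every cube $\Lambda$ of side $\ell\ge1$ and every $\delta\in(0,1]$,
$$\mathbb P\big(\exists k:\ \lambda_{k+1}(\Lambda)\le E,\ \lambda_{k+1}(\Lambda)-\lambda_k(\Lambda)\le\delta\big)\le C_E\,\ell^{4d}\,\delta\log^{12}(2/\delta).$$

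*Proof.* Take the partition $O_1,\dots,O_M$ of Lemma 3.1. Let $\sigma_{k,i}$ be the quantity of Lemma 4.2 for the operator $H_\Lambda$ and $V=1_{O_i}$. Write $\xi=\xi^\perp+s1_{O_i}$; the Gaussian variable $s$ has density at most $1$. Conditioning on $\xi^\perp$ and using (F2) and Lemma 4.2,
$$\mathbb E\big[\sigma_{k,i}^2;\ \lambda_{k+1}-\lambda_k\le\delta\big]\le8k\delta.$$

Suppose $K_\Lambda\le K$ and $\lambda_{k+1}\le E$. Then $k<M$. The complex function $u=\varphi_k+\mathrm i\varphi_{k+1}$ satisfies $\|u\|^2=2$ and $\|u-\Pi u\|^2\le\frac12$. Moreover,
$$\sigma_{k,i}\ge\Big|\int_{O_i}u^2\Big|=\Big|\int_{O_i}(\Pi u)^2+\int_{O_i}(u-\Pi u)^2\Big|.$$
Since $\Pi u$ is constant on $O_i$, we get $\sum_i\sigma_{k,i}\ge\|\Pi u\|^2-\|u-\Pi u\|^2\ge1$. Therefore $M\sum_i\sigma_{k,i}^2\ge1$.

Summing over $k<M$, the probability is at most $8M^4\delta+\mathbb P(K_\Lambda>K)$. Take $K=C\log^{1/\alpha}(2/\delta)$ and note that $2d/\alpha\le12$. ∎

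As in [DE], a level-spacing bound and an energy shift together give a Minami estimate. We also keep track of the energy.

**Corollary 4.4.** There are $\gamma\in(0,\frac14)$ and $\rho''>\rho$ such that, for every cube $\Lambda$ of side $\ell\ge1$ and every interval $I$, possibly unbounded, with $E=\sup I\le-1$,
$$\mathbb E(N_\Lambda(I)-1)_+\le C\ell^{4d}\big((|I|\wedge1)\,e^{-\rho''|E|^\alpha}\big)^{1+\gamma}.$$

*Proof.* Choose $\gamma$ so small that $\rho''=(1-4\gamma)\rho'/(1+\gamma)$ exceeds $\rho$.

Suppose $\delta=|I|\le1$. Let $\nu=\sum_{k\ge2}1\{\lambda_k-\lambda_{k-1}\le\delta\}\delta_{\lambda_k}$, so that $(N_\Lambda(I)-1)_+\le\nu(I)$. Let $\mathcal G$ be the event that two nonpositive eigenvalues are within $\delta$ of each other. By Lemma 4.1,
$$\mathbb E\nu(I)\le C\ell^{d/2}\delta\ \mathbb E\big[N_\Lambda(0)\,1_{\mathcal G}\,1\{\lambda_2\le E+1\}\big].$$
Apply Hölder's inequality with exponents $\frac1{2\gamma},\frac1{2\gamma},\frac1{1-4\gamma}$. Then use (3.4), the bound $\mathbb P(\mathcal G)\le C\ell^{4d}\delta^{1/2}$, and Proposition 3.3.

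If $|I|>1$, apply Hölder's inequality directly to $N_\Lambda(0)1\{\lambda_2\le E\}$. ∎

## 5. Localization

### 5.1 Multiscale analysis

We use a version of the scheme of [FS, DK, GK]. Fix $D$, either a box or $\mathbb R^d$; no constant will depend on it. Put $U_r(z)=\Lambda_r(z)\cap D$. An empty box has empty spectrum.

Let $\ell_0$ be a large perfect square, let $\ell_{j+1}=\ell_j^2$, and let $E_1\le-2$ be very negative, depending on $\ell_0$. For $z\in\mathbb Z^d$ we define sets of bad energies $\mathcal B_j(z)\subset(-\infty,E_1]$.

The set $\mathcal B_0(z)$ is the whole half-line if $\lambda_1(U_{\ell_0}(z))\le E_1/2$, and is empty otherwise. With $\ell=\ell_j$ and $L=\ell^2$, an energy $E\le E_1$ lies in $\mathcal B_{j+1}(z)$ if at least one of the following holds:

- (a) $\kappa_{U_L(z)}>L$;
- (b) $E$ is within $e^{-\sqrt\ell}$ of the spectrum of $H_{U_r(z)}$ for some integer $1\le r\le L$;
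- (c) $E\in\mathcal B_j(y)$ for $2\sqrt\ell$ lattice points $y$ with $|y-z|\le L-\ell$ and mutual distances greater than $2\ell$.

Thus $\mathcal B_j(z)$ depends only on the operators in sub-boxes of $\Lambda_{\ell_j}(z)$.

**Proposition 5.1.** The parameters can be chosen so that the following hold.

(i) If $|y-z|>2\ell_j$, then $\mathbb P(\mathcal B_j(y)\cap\mathcal B_j(z)\ne\emptyset)\le p_j:=\exp(-\ell_j^{1/5})$.

(ii) If $E\le E_1$ and $E\notin\mathcal B_j(z)$, every $E$-solution in $\Lambda_{\ell_j}(z)$ satisfies
$$\|u\|_z\le e^{-\ell_j}\|u\|_{L^2(\Lambda_{\ell_j}(z))}.$$

*Proof.* (i) For $j=0$, take $E_1$ negative enough. If the sets intersect at level $j+1$, then (a) or (c) occurs at one of the two points, or (b) occurs at both with the same energy. We bound these three cases respectively by Lemma 3.1, by grouping the points of (c) into independent pairs, and by independence together with (3.4) and (4.1). The total probability is at most
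$$CL^de^{-cL^\alpha}+2\big((2L)^{2d}p_j\big)^{\sqrt\ell}+CL^{3d+2}e^{-\sqrt\ell}.$$
For large $\ell_0$ this is at most $e^{-\ell^{2/5}}=p_{j+1}$.

(ii) We prove the bound with factor $e^{-\mu_j\ell_j}$, where $\mu_0=2$ and $\mu_{j+1}=\mu_j-12\ell_j^{-1/2}$. For large $\ell_0$, all $\mu_j\ge1$.

For $j=0$, take a cutoff $\chi\in C_c^\infty(\Lambda_{\ell_0}(z))$ equal to $1$ on the cell of $z$, with $|\nabla\chi|\le1$. By (2.2), $\frac12|E_1|\,\|\chi u\|^2\le\|u\nabla\chi\|^2$. So it suffices that $|E_1|\ge2e^{4\ell_0}$.

For the induction step put $r_i=i(\ell+3)$ and $X_i=\|u\|_{L^2(\Lambda_{r_i}(z))}$, for $1\le i\le\ell-3$. Call $i\le\ell-4$ *good* if $E\notin\mathcal B_j(y)$ whenever $r_i\le|y-z|\le r_i+3$. Shells whose indices differ by at least $2$ are more than $2\ell$ apart. Since (c) fails, at least $\ell-5\sqrt\ell$ indices are good.

For good $i$, apply Lemma 2.2 in $\Lambda_{r_i+3}(z)$. The failure of (a) and (b), and the induction hypothesis, give
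$$X_i\le CLe^{\sqrt\ell}\cdot L^{d/2}e^{-\mu_j\ell}X_{i+1}\le e^{2\sqrt\ell-\mu_j\ell}X_{i+1}.$$
For the other indices, $X_i\le X_{i+1}$. Finally, $(\mu_j\ell-2\sqrt\ell)(\ell-5\sqrt\ell)\ge\mu_{j+1}L$. ∎

### 5.2 Local traces

Write $\omega(r)$ for any function of the form $Ce^{-cr^{1/10}}$. For a box $D$ with eigenpairs $(\lambda_k,\varphi_k)$, define
$$\Gamma_D^E(y,z)=\sum_{\lambda_k\le E}\|\varphi_k\|_y\|\varphi_k\|_z,\qquad\tau_z(f,D)=\sum_kf(\lambda_k)\|\varphi_k\|_z^2.$$
If $E\le E_1$ and $2\ell_j<|y-z|\le2\ell_{j+1}$, Proposition 5.1(ii) gives
$$\Gamma_D^E(y,z)\le\big(e^{-\ell_j}+1\{\mathcal B_j(y)\cap\mathcal B_j(z)\neq\emptyset\}\big)\sum_{\lambda_k\le E}\|\varphi_k\|_{L^2(\Lambda_{\ell_j}(y))}\|\varphi_k\|_{L^2(\Lambda_{\ell_j}(z))}.\tag{5.1}$$
The sum is at most $N_D(0)$. Hence, if $D$ has sides at most $L$ with $L\ge1$, then for all $y,z$
$$\|\Gamma_D^{E_1}(y,z)\|_{L^4(\mathbb P)}\le L^d\omega(|y-z|).\tag{5.2}$$

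Put $\|f\|_{\rm BL}=\|f\|_\infty+\operatorname{Lip}f$.

**Lemma 5.2.** If $f$ vanishes on $[E_1,\infty)$, then for every box $D$, every $z$ and every $r\ge4$,
$$\big\|\tau_z(f,D)-\tau_z(f,D\cap\Lambda_r(z))\big\|_{L^2(\mathbb P)}\le\|f\|_{\rm BL}\,\omega(r).$$

*Proof.* Let $(\lambda_j',\varphi_j')$ be the eigenpairs on $U=D\cap\Lambda_r(z)$. Take $\chi$ and $S$ as in Lemma 2.2. By Parseval's identity, the difference equals
$$\sum_{k,j}\big(f(\lambda_k)-f(\lambda_j')\big)\langle\varphi_k,1_z\varphi_j'\rangle\langle\varphi_j',\chi\varphi_k\rangle.$$
We have
$$|f(\lambda)-f(\lambda')|\le2\|f\|_{\rm BL}\min(1,|\lambda-\lambda'|)\big(1_{\lambda\le E_1}+1_{\lambda'\le E_1}\big).$$
For the first indicator, use Cauchy–Schwarz in $j$ and Lemma 2.2 for $H_U$. For the second, use Cauchy–Schwarz in $k$ and Lemma 2.2 for $H_D$. The difference is then at most
$$C\|f\|_{\rm BL}\,\kappa_D\sum_y\big(\Gamma_D^{E_1}(y,z)+\Gamma_U^{E_1}(y,z)\big),$$
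where $y$ ranges over the cells meeting $S$.

By (3.4) and (5.2), this proves the lemma when $D\subset\Lambda_{2r}(z)$. The general case follows by telescoping over the boxes $D\cap\Lambda_{2^ir}(z)$. ∎

Take $r=4$ and a Lipschitz $f\ge0$ equal to $1$ on $(-\infty,E_1-1]$. This shows that $\tau_z(1_{(-\infty,E_1-1]},D)$ is bounded in $L^2(\mathbb P)$, uniformly in $D$ and $z$. For $E=E_1-1$, the sum in (5.1) therefore has $L^2(\mathbb P)$ norm at most $C\ell_j^d$. Uniformly in the box $D$, we obtain
$$\mathbb E\,\Gamma_D^{E_1-1}(y,z)\le\omega(|y-z|).\tag{5.3}$$

### 5.3 Proof of Theorem 1

Let $H_{\max}$ have as domain those $u\in L^2\cap e^WH^1_{\rm loc}$ for which some $f\in L^2$ satisfies $q(v,u)=\langle v,f\rangle$ for all compactly supported $v\in e^WH^1$. Set $H_{\max}u=f$. This operator commutes with complex conjugation.

It is also symmetric. Take cutoffs $\chi,\theta$ supported in $\Lambda_{3R}(0)$, with gradients $O(1/R)$, such that $\chi=1$ on $\Lambda_R(0)$ and $\theta=1$ near $\operatorname{supp}\chi$. For real $u,v$ in the domain, Lemma 2.1 and (2.2) give
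$$\langle\chi u,H_{\max}v\rangle-\langle H_{\max}u,\chi v\rangle=J_\chi(\theta u,\theta v)=O\big(\kappa_{\Lambda_{3R}(0)}/R\big).$$
By Lemma 3.1 and Borel–Cantelli, this tends to $0$ almost surely.

For $f\in L^2$ put $u_L=(H_{D_L}\pm i)^{-1}1_{D_L}f$. These functions are bounded in $L^2$, and by (2.2) the $e^{-W}u_L$ are bounded in $H^1_{\rm loc}$. Every weak limit solves $(H_{\max}\pm i)u=f$. So $H_{\max}$ is self-adjoint, and the resolvents converge weakly, hence strongly.

The same argument applies to the mollified operators on $\mathbb R^d$, with $W_\varepsilon$ in place of $W$. Thus $H=H_{\max}$. The local $H^1$ bound also shows that $1_z(H+i)^{-1}$ is compact.

Let $E_0<E_1-1$. For continuous $f$ with $|f|\le1$, supported in $(-\infty,E_1-1]$, strong convergence gives
$$\|1_yf(H)1_z\|\le\liminf_{L\to\infty,\ L\in\mathbb N}\Gamma_{D_L}^{E_1-1}(y,z).$$
This passes to bounded pointwise limits, in particular to $f(E)=e^{-itE}1_{E\le E_0}$. Fatou's lemma and (5.3) give the dynamical bound. It is summable in $y$, so the RAGE theorem gives pure point spectrum.

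For exponential decay, use Proposition 5.1 with $D=\mathbb R^d$. By Borel–Cantelli, almost surely for every $z$ and all large $j$, the set $\mathcal B_j(z)$ is disjoint from every $\mathcal B_j(y)$ with $2\ell_j<|y-z|\le6\ell_{j+1}$.

Let $\varphi$ be a real normalized eigenfunction with eigenvalue $E\le E_0$, and choose $z$ with $\|\varphi\|_z\neq0$. Then $E\in\mathcal B_j(z)$ for large $j$. So all $y$ as above satisfy
$$\|\varphi\|_y\le e^{-\ell_j/2}\max_{|y'-y|\le\ell_j}\|\varphi\|_{y'}.$$
If $4\ell_j\le|x-z|\le4\ell_{j+1}$, we can iterate this $\lfloor|x-z|/2\ell_j\rfloor$ times starting from $x$. This gives $\|\varphi\|_x\le e^{-|x-z|/8}$. ∎

## 6. Proof of Theorem 2

**Smoothness.** We combine localization with smoothing in finite volume, an idea also used in [DKM]. Let $p_r$ be the density of the measure $f\mapsto\mathbb E\tau_0(f,\Lambda_r(0))$. By Lemma 4.1,
$$|p_r^{(j)}(E)|\le C_j\,r^{(j+3)d/2}N(E+1).\tag{6.1}$$
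Let $E\le E_1-1$. Test $p_{2r}-p_r$ against the $j$-th derivative of a mollifier of width $\delta\le1$ centred at $E$. Lemma 5.2 and (6.1) give
$$|p_{2r}^{(j)}(E)-p_r^{(j)}(E)|\le C_j\big(\delta^{-j-2}\omega(r)+\delta\,r^{(j+4)d/2}\big).$$
Take $\delta=\omega(r)^{1/(j+3)}$. Along powers of two, $p_r$ then converges on $(-\infty,E_1-1]$ to a smooth function $n$, with
$$|n^{(j)}-p_r^{(j)}|\le C_je^{-c_jr^{1/10}}.\tag{6.2}$$

For $f$ with compact support in $(-\infty,E_1-1]$, Lemma 5.2 now gives
$$\Big|\mathbb E\tau_z(f,D)-\int fn\Big|\le\|f\|_{\rm BL}\,\omega(r)\qquad\text{whenever }\Lambda_r(z)\subset D.\tag{6.3}$$
Sum this over the cells of $D_L$. Each cell near the boundary contributes $O(1)$, so $N'=n$. By truncation, (6.3) also holds when the support of $f$ is unbounded below.

**The logarithmic derivative in finite volume.** Put $G_\ell(E)=\ell^{-d}\,\mathbb P(\lambda_1(D_\ell)\le E)$. By the proof of Lemma 4.1, $\lambda_1(D_\ell)$ has a smooth positive density.

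Let $\Phi$ be the standard normal distribution function. Ehrhard's inequality [Eh] implies that $t\mapsto\Phi^{-1}(\mathbb P(X\le t))$ is concave whenever $X$ is a finite supremum of countably many jointly Gaussian variables. This applies to $-\lambda_1$ for the mollified operator. Letting $\varepsilon\to0$, we find that
$$\Psi(t)=\Phi^{-1}\big(\mathbb P(-\lambda_1(D_\ell)\le t)\big)$$
is concave.

Fix $m$ and let $\ell=t^m$. By (3.6), $\Psi(s)\sim\sqrt{2\rho}\,s^{\alpha/2}$ uniformly for $s\in[t/2,2t]$. The derivative of a concave function lies between its forward and backward difference quotients. Taking increments $\eta t$ and then letting $\eta\to0$ gives $\Psi'(s)\sim\frac\alpha2\sqrt{2\rho}\,t^{\alpha/2-1}$, uniformly for $|s-t|\le3$. Since $\Phi'(x)/(1-\Phi(x))\sim x$,
$$(\log G_\ell)'(E)\sim\alpha\rho\,t^{\alpha-1}\qquad\text{uniformly for }|E+t|\le3.\tag{6.4}$$

**Passage to infinite volume.** Cover space by cubes of side $\ell$ with overlaps of width $\sqrt\ell$. Then (2.3) gives
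$$\ell^{-d}\,\mathbb EN_{D_\ell}(E)\le N(E)\le(\ell-\sqrt\ell)^{-d}\,\mathbb EN_{D_\ell}(E+C/\ell).$$
By Corollary 4.4 and (3.6), eigenvalues other than the first contribute only a fraction $O(e^{-ct^\alpha})$ of these expectations. Using (6.4) and $\alpha\le1$, we get
$$N(E)=(1+O(t^{-m/2}))\,G_\ell(E)\qquad\text{for }|E+t|\le2.\tag{6.5}$$
In particular, $\log N(-t)\sim-\rho t^\alpha$ and $N(-t+2)\le CN(-t)$.

Use (6.1) and (6.2) with $j=1$ and $r$ a power of two of order $t^{20}$. They give $|n'(E)|\le Ct^{40d}N(-t)$ for $|E+t|\le1$. Now take $\delta=t^{-40d-1}$ and $m=80d+4$. Taylor's formula and (6.5) give
$$n(-t)=\frac{G_\ell(-t+\delta)-G_\ell(-t)}\delta+O\big(t^{-1}N(-t)\big).$$
By (6.4), the right side is asymptotic to $\alpha\rho\,t^{\alpha-1}N(-t)$.

Finally, fix $E_0\le E_1-3$ such that
$$\tfrac12\alpha\rho|E|^{\alpha-1}\le n(E)/N(E)\le2\alpha\rho|E|^{\alpha-1}\qquad\text{for }E\le E_0+2.\tag{6.6}$$
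This proves Theorem 2. ∎

Let $I$ be an interval with $E=\sup I\le E_0+1$, and write $N(I)=\int_In$. By (6.6),
$$N(I)\ge c(|I|\wedge1)|E|^{-1}N(E+1)\ge c(|I|\wedge1)e^{-\rho''|E|^\alpha}.$$
For a box $U$ in a cube $\Lambda$ of side $\ell\ge1$, Lemma 4.1 and Corollary 4.4 therefore give
$$\mathbb EN_U(I)\le C\ell^{2d}|E|\,N(I),\tag{6.7}$$
$$\mathbb E(N_\Lambda(I)-1)_+\le C\ell^{4d}N(I)^{1+\gamma}.\tag{6.8}$$

## 7. Proof of Theorem 3

We reduce to independent boxes, following Minami [Mi] and, for the spatial component, Killip and Nakano [KN].

Put $u_L(E)=L^d(N(E)-N(E_L))$. Fix a nonnegative $f\in C^1_c(\mathbb R)$ supported in $[-a,a]$, with $a\ge1$. Put $f_L=f\circ u_L$ and $I_L=u_L^{-1}([-a,a])$. For large $L$,
$$N(I_L)\le2aL^{-d},\qquad-C\log^2L\le\sup I_L\le E_0+1,\qquad\|f_L\|_{\rm BL}\le CL^d.$$
The lower bound on $\sup I_L$ holds because $N(\sup I_L)\ge L^{-d}$.

Fix $\epsilon\in(0,\gamma/4]$. Let $\ell\sim L^\epsilon$ be an odd integer, and let $r=\ell^{1/(4d)}$. Then $\omega(r)$ decays faster than any power of $L$. By (6.3),
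$$\mathbb E\tau_z(f_L,D)=L^{-d}\Big(\int_{-T}^\infty f+o(1)\Big)\qquad\text{if }\Lambda_r(z)\subset D.\tag{7.1}$$
By Lemma 5.2 and (6.7), for every box $D$ and every $z$,
$$\mathbb E\tau_z(f_L,D)\le Cr^{2d}L^{-d}\log^2L.\tag{7.2}$$

Consider the cubes $\Lambda^i=y_i+D_\ell$, with $y_i\in(\ell+1)\mathbb Z^d$, that lie in $D_L$. There are $(1+o(1))(L/\ell)^d$ of them, and their operators are independent. Define
$$\tilde\Xi_L=\sum_i\sum_k\delta_{(u_L(\lambda_k(\Lambda^i)),\,y_i/L)}.$$

Call a cell $z$ *interior* if $\Lambda_r(z)\subset\Lambda^i$ for some $i$. For such a cell, Lemma 5.2 gives
$$\mathbb E|\tau_z(f_L,D_L)-\tau_z(f_L,\Lambda^i)|\le L^d\omega(r).$$
The other cells have negligible total expected contribution:

- For the operators $H_{\Lambda^i}$, they form a fraction $O(r/\ell)$ of all cells. By (7.2) they contribute $O(r^{2d+1}\ell^{-1}\log^2L)=o(1)$.
- For $H_{D_L}$, the cells within distance $r$ of $\partial D_L$ are handled in the same way. The remaining ones number $o(L^d)$ and satisfy (7.1).

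For every continuous $\phi$ on $\overline{D_1}$, uniform continuity now yields
$$\mathbb E\big|\Xi_L(f\otimes\phi)-\tilde\Xi_L(f\otimes\phi)\big|\to0.\tag{7.3}$$

The same estimates and (6.8) give
$$\mathbb E\operatorname{Tr}f_L(H_{\Lambda^i})=\Big(\frac\ell L\Big)^d\Big(\int_{-T}^\infty f+o(1)\Big),\qquad\mathbb E(N_{\Lambda^i}(I_L)-1)_+\le CL^{-d}=o\Big(\frac{\ell^d}{L^d}\Big).\tag{7.4}$$
Thus $\tilde\Xi_L$ is a sum of independent, individually negligible point processes. Its intensity converges to Lebesgue measure on $(-T,\infty)\times\overline{D_1}$. On compact sets, the total expected number of points beyond the first in each summand tends to zero. By the Poisson limit theorem, $\tilde\Xi_L$ converges to the stated process.

The products $f\otimes\phi$ span a dense set of test functions, and the expected masses are locally bounded. So (7.3) transfers the limit to $\Xi_L$. The statement at fixed $E$ follows because $N$ is $C^1$ and $n(E)>0$. ∎

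## 8. Proof of Theorem 4

By Theorem 2, locally uniformly in $s$,
$$L^dN(-a_L+b_Ls)\to e^s.\tag{8.1}$$
Apply Theorem 3 with $E_L=-\infty$. The unfolded eigenvalues are nonnegative, and the limiting points have distinct first coordinates. Hence the ordered pairs $(L^dN(\lambda_k),m_k)$ converge jointly in law. With (8.1), this proves (a), except for the coordinate $x_k/L$. That coordinate follows from the $L^2$ convergence in (b), which we now prove.

Put $t=a_L$, so that $\rho t^\alpha\sim d\log L$. Take $\ell\sim L^\epsilon$ as in §7. For sufficiently small $\epsilon,c_0>0$, the following hold with probability tending to one:

1. $R_z^2\le(2\rho+o(1))t^\alpha$ for all $|z|\le L\log L$, by (3.1).
2. $\lambda_2(\Lambda_\ell(z))>-(1-c_0)t$ for the same $z$, by Proposition 3.3.
3. $\Gamma_{D_L}^{E_1-1}(y,z)\le L^{-100}$ whenever $|y-z|\ge\ell/4$, by (5.3).
4. $\lambda_k=-(1+o(1))t$.

We argue along an arbitrary sequence of realizations with these properties. Write $\varphi=\varphi_k$.

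**Concentration at scale $t^{-1/2}$.** Let $z_0$ maximize $\|\varphi\|_z$. By property 3, the norm of $\varphi$ outside $\Lambda_{\ell/2}(z_0)$ is at most $L^{-50}$. Take a cutoff $0\le\chi\le1$ supported in $\Lambda_\ell(z_0)$ and equal to $1$ on $\Lambda_{\ell/2}(z_0)$, with $|\nabla\chi|\le1$.

Let $\bar x$ be the barycentre of $(\chi\varphi)^2$. For a unit vector $e$, let $v=\|e\cdot(x-\bar x)\chi\varphi\|^2$. For $f=(s+s'e\cdot(x-\bar x))\chi$, identity (2.2) gives
$$q(f\varphi)-\lambda_k\|f\varphi\|^2=\|\varphi\nabla f\|^2\le3s'^2+o(1)s^2,\qquad\|f\varphi\|^2=s^2\|\chi\varphi\|^2+s'^2v.$$
By min–max, $\lambda_2(\Lambda_\ell(z_0))\le\lambda_k+\max(3/v,o(1))$. Properties 2 and 4 then force $v\le C/t$.

**Convergence in $L^2$.** Let $z$ be a lattice point nearest to $\bar x$. Let $\theta\in C_c^\infty(B+z)$ be a cutoff equal to $1$ on $\Lambda_1(z)$. The variance bound gives $\|\varphi-\theta\varphi\|\to0$, and (2.2) gives $q(\theta\varphi)\le-(1-o(1))t$.

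By property 1, Lemma 3.2 applies. It provides points $y$ and signs such that
$$\tilde\varphi:=\pm t^{-d/4}\varphi(y+\cdot/\sqrt t)\to\psi_*,\qquad t^{-1}h(y+\cdot/\sqrt t)\to-Q^2\qquad\text{in }L^2.$$
The variance bound also gives $y-\bar x=O(t^{-1/2})$.

The remainder $\xi-h$ is bounded in $C^{-7/4}$ near $y$. So $t^{-1}(\xi-h)(y+\cdot/\sqrt t)$ is $O(t^{-1/8})$ as a distribution, and the rescaled noise converges to $-Q^2$.

**Uniform convergence.** Fix $\eta$. By (3.2), on each $(B+z')\cap D_L$ the function $w=\varphi/g$ solves
$$-\operatorname{div}(g^2\nabla w+\mathbf fw)+\mathbf f\cdot\nabla w+(f_0+g^2h-\lambda_kg^2)w=0,$$
with zero boundary values on $\partial D_L$. After dilation by $\sqrt t$, the first-order coefficients are bounded. By property 1, the zeroth-order coefficient is bounded in $L^2$ on unit balls.

Since $2>d/2$, the De Giorgi–Moser estimates apply, up to the boundary [LU, Ch. 3, §§13–14]. They bound a Hölder norm of the rescaled $w$ on any unit ball by a constant times its $L^2$ norm on the doubled ball.

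Taking $\eta=\frac1{10}$ shows that $\tilde\varphi$ is continuous, uniformly bounded, and uniformly small far from the origin. Taking $\eta$ arbitrarily small shows that, on compact sets, $\tilde\varphi$ is within $2\eta\|\tilde\varphi\|_\infty$ of an equicontinuous family. With the $L^2$ convergence, this gives $\tilde\varphi\to\psi_*$ uniformly.

The function $\psi_*$ has its unique maximum at the origin. Hence $\sqrt t\,(x_k-y)\to0$, and we may replace $y$ by $x_k$. ∎

## 9. Proof of Theorem 5

Let $V(x)=b_L|x|_2/L$. The operator is defined by closing the form $q(u)+\int V|u|^2$ from compactly supported functions. By Lemma 3.1, $\kappa_{\Lambda_1(z)}=O(\log^2|z|)$ almost surely. So (2.2), applied with the partition $(\chi_z)$, shows that this form is closable and bounded below, and that the resolvent is compact.

Use the cubes $\Lambda^i$ of §7, now for all $y_i\in(\ell+1)\mathbb Z^d$, with $\epsilon$ as in §8. Put
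$$\hat\Lambda^i=y_i+D_{\ell+\sqrt\ell},\qquad e_i=\lambda_1(\Lambda^i)+V(y_i).$$
As in (2.3), with $\delta=C(b_L\ell/L+1/\ell)=o(b_L)$,
$$\#\{i:e_i\le E-\delta\}\le\#\{k:\lambda_k\le E\}\le\sum_iN_{\hat\Lambda^i}(E-V(y_i)+\delta).\tag{9.1}$$

We use three estimates. First, (7.4) and (8.1) give, locally uniformly in $s$,
$$\mathbb P(\lambda_1(\Lambda^i)\le-a_L+b_Ls)\sim(\ell/L)^de^s.$$
Second, $\mathbb EN_\Lambda(E)\le|\Lambda|N(E)$ for every cube $\Lambda$. Third, integrating (6.6) gives $L^dN(-a_L-b_Lv)\le Ce^{-c\sqrt v}$ for $v\ge0$.

Take $E=-a_L+b_Ls$. By these estimates, (8.1) and dominated convergence, the expectations of both outer terms in (9.1) tend to $\int e^{s-|x|_2}dx$. The three terms are integers, so they coincide with probability tending to one.

The same estimates and independence show that the ordered points $((e_i+a_L)/b_L,\,y_i/L)$ converge to those of the stated Poisson process. Let $e_{(k)}$ be the $k$-th smallest $e_i$. Applying (9.1) on finite grids of values of $s$ gives $\lambda_k=e_{(k)}+o(b_L)$ in probability.

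Let $\psi_k$ be the ground state of the cube corresponding to $e_{(k)}$. The $\psi_k$ are orthonormal, and $\psi_k$ has energy $\lambda_k+o(b_L)$. Writing $\psi_k=\sum_jc_j\varphi_j$, this says
$$\sum_jc_j^2(\lambda_j-\lambda_k)=o(b_L).$$
Assume inductively that $\|\psi_j\mp\varphi_j\|\to0$ for $j<k$. Then $c_j\to0$ for $j<k$, by orthogonality. The rescaled gaps $(\lambda_{j+1}-\lambda_j)/b_L$ converge in law to finite positive variables, so $\sum_{j>k}c_j^2\to0$ as well. Thus $\|\psi_k\mp\varphi_k\|\to0$ in probability.

Finally, $\psi_k$ is a Dirichlet eigenfunction of a cube $\Lambda_{\ell/2}(y_i)$, with $|y_i|=O(L)$ in probability and eigenvalue $-(1+o(1))a_L$. The concentration and $L^2$ steps of §8 apply to it unchanged. They provide the centre $x_k=y_i+O(\ell)$ and the limiting shape. ∎
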